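\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,tikz}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\sm}{\setminus}

\begin{document}

\title{A polydisk contains infinitely many knotted Chekanov tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the polydisk $P(3,7)$ contains infinitely many monotone Lagrangian tori which are all Hamiltonian isotopic in $\R^4$ to the same Chekanov torus, and no two of which are Hamiltonian isotopic in the cylinder $Z(3)$. The constant $3$ is sharp: the tori become Hamiltonian isotopic in every wider cylinder. They also give infinitely many inequivalent tori in closed ruled surfaces. Counts of Maslov index two disks in the cylinder do not distinguish them. We distinguish them by a new invariant, a chord diagram formed by the ends of Maslov index zero holomorphic cylinders, and we show that the diagram of every closed plane curve is realized.
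\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

In this paper we introduce an invariant of Lagrangian tori in symplectic four-manifolds which records the cyclic order of the ends of holomorphic curves, rather than the number of such curves. We use it to show that the Hamiltonian classification of Chekanov tori in a bounded convex domain can be infinite. The argument has two steps. First, we show that the holomorphic cylinders of minimal area in the complement of a Lagrangian torus form a chord diagram, well defined up to two elementary moves. Second, we construct tori which fiber over a prescribed immersed plane curve, and we identify their chord diagram with the Gauss diagram of that curve.

\subsection{Scientific Context}
The known Hamiltonian classifications of Lagrangian surfaces in a Darboux ball agree with what holomorphic disks predict. The Legendrian unknot has one exact filling \cite{EP96}. B.~Thomson \cite{Tho25} showed that the Legendrian Hopf link has exactly two, of Clifford and of Chekanov type, which confirms a case of R.~Casals' conjecture that fillings correspond to cluster seeds \cite{Cas22}. For closed surfaces, the Chekanov torus \cite{Che96} and Vianna's tori \cite{Via16} are distinguished from the Clifford torus by their disk potentials, and Dimitroglou Rizell classified the tori near a Whitney sphere \cite{DR19a}. See \cite{PS24} for a survey.

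The proofs in \cite{DR19a,Tho25} make the Lagrangian fiber over an \emph{embedded} plane curve, and then classify such curves. A general torus should only be expected to fiber over an \emph{immersed} curve, as the neck-stretching analysis of \cite{DGI16} indicates. It is natural to ask whether the crossings of this curve carry information that disks miss. We show that they do. Suppose that the fibers have area $3$ and that the torus meets them in circles bounding disks of area $1$. Two such disks fit disjointly in a fiber but three do not, so the curve can have double points and cannot have triple points. Plane curves up to homotopy without triple points are called \emph{doodles} \cite{FT79,Kho97}, and there are infinitely many of them.

Tori that are standard in $\R^4$ but knotted in a subdomain were found by Dimitroglou Rizell \cite{DR19b}, using disk potentials, and by Hind and Zhang \cite{HZ21}, using the shape invariant. Brendel, Hauber and Schmitz \cite{BHS24} found arbitrarily many inequivalent small tori in almost toric four-manifolds, using displacement energy. We know of no earlier infinite family of pairwise non-isotopic tori in a bounded convex domain of $\R^4$ which are all Hamiltonian isotopic in $\R^4$.

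Two ideas that we use come from earlier work. The fact that certain curves cannot share an asymptotic orbit is adapted from \cite[Lemma 5.13]{DGI16}, and is also used in \cite{Tho25}. Pairs of circles on a sphere, each bounding more than a third of its area, and the annuli between them, appear in the non-displaceability theorem of Mak and Smith \cite{MS21}.

\subsection{Main Result}
Let $D(a)\subset\C$ be the open round disk of area $a$, and let $S^2(a)\supset D(a)$ be the sphere of area $a$. Write $P(a,b)=D(a)\times D(b)$ and $Z(a)=D(a)\times\C$. Let $\Theta(a)\subset\R^4$ be the Chekanov torus whose Maslov index two disks have area $a$.

\begin{thm}\label{thm:main}
Let $2<A\leq 3$. There is an infinite sequence of monotone Lagrangian tori $L_N\subset P(A,7)$ with the following properties.
\begin{itemize}
\item[(a)] Each $L_N$ is Hamiltonian isotopic in $\R^4$ to $\Theta(1)$.
\item[(b)] For $N\neq N'$ and $C\geq A$, the tori $L_N$ and $L_{N'}$ are Hamiltonian isotopic in $Z(C)$ if and only if $C>3$.
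\item[(c)] Let $(X,\omega)$ be a closed symplectic four-manifold with integral class $[\omega]$ which contains $S^2(3)\times D(7)$ as an open symplectic submanifold. Then the tori $L_N\subset X$ lie in infinitely many orbits of the symplectomorphism group of $X$.
\end{itemize}
\end{thm}

Part (b) applies to every domain between $P(A,7)$ and $Z(3)$, for instance to long ellipsoids. Part (c) applies to $S^2(3)\times\Sigma$ for every closed surface $\Sigma$ of integer area at least $7$. By (a) and the maximum principle, all the $L_N$ have the same disk potential in $P(A,7)$ and in $Z(3)$. Thus the disk potential is far from a complete invariant of monotone tori in a four-dimensional convex domain.

If the second factor is unbounded, every plane curve is realized. In Section \ref{sec:diagrams} we associate a reduced chord diagram $\cD(\gamma)$ to each generic closed plane curve $\gamma$.

\begin{thm}\label{thm:all}
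Let $2<A\leq3$. To each generic closed plane curve $\gamma$ one can associate a Lagrangian torus $L(\gamma)\subset Z(A)$, Hamiltonian isotopic in $\R^4$ to $\Theta(1)$, so that the following holds. If $L(\gamma)$ and $L(\gamma')$ are Hamiltonian isotopic in $Z(3)$, then $\cD(\gamma)=\cD(\gamma')$. Any two of these tori are Hamiltonian isotopic in $Z(C)$ for every $C>3$.
\end{thm}

These results concern closed tori, and they do not decide Casals' conjecture on exact fillings. We also do not know whether our diagram is a complete invariant, or whether a round ball contains a family as in Theorem \ref{thm:main}.

\medskip
{\bf Structure of the manuscript}.
\begin{itemize}
\item[(i)] Section \ref{sec:prelim} gives a criterion for recognizing Chekanov tori, develops the combinatorics of chord diagrams, and states the facts on punctured holomorphic curves that we use.
\item[(ii)] Section \ref{sec:invariant} defines the chord diagram of a Lagrangian torus and proves its invariance. No gluing theorem is needed.
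\item[(iii)] Section \ref{sec:fibered} constructs the tori and computes their diagrams.
\item[(iv)] Section \ref{sec:isotopies} constructs the Hamiltonian isotopies in wider cylinders and finishes the proofs of both theorems.
\end{itemize}

\section{Preliminary ingredients}\label{sec:prelim}

Throughout, $S^1=\R/\Z$, homology has integer coefficients, and $\mu$ is the Maslov class. We use the standard fact that a Lagrangian isotopy along which the periods of a Liouville form are constant is induced by a compactly supported Hamiltonian isotopy. We call such an isotopy \emph{exact}.

\subsection{Chekanov Tori}
Let $\iota$ be a symplectic embedding into $\R^4$ of a neighborhood of $\overline{D(r)}\times S^1$ in $\C\times T^*S^1$, where $S^1$ is the zero section. We call $\iota$ \emph{balanced} if the loop $\iota(\{z\}\times S^1)$ on the torus $\iota(\partial D(r)\times S^1)$ has zero action and zero Maslov index. The cotangent lift $\iota_0$ of the map $\R\times S^1\to\R^2$, $(x,\theta)\mapsto e^{x+2\pi i\theta}$, is balanced. The torus $\iota_0(\partial D(r)\times S^1)$ is $\Theta(r)$, as defined in \cite{Che96}.

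\begin{lemma}\label{lem:chekanov}
If $\iota$ is balanced, then $\iota(\partial D(r)\times S^1)$ is Hamiltonian isotopic in $\R^4$ to $\Theta(r)$.
\end{lemma}

\begin{proof}
For $0<\rho\leq r$ the torus $\iota(\partial D(\rho)\times S^1)$ has periods $(\rho,0)$. Rescaled by $\sqrt{r/\rho}$, these tori form an exact isotopy. It therefore suffices to compare $\iota$ and $\iota_0$ for small $\rho$.

The cores $\iota(\{0\}\times S^1)$ and $\iota_0(\{0\}\times S^1)$ have zero action and are smoothly isotopic. We can make the action vanish throughout the isotopy by adding small coils, in the symplectic normal planes, along a short arc. The isotropic neighborhood theorem extends the isotopy to a path of germs of symplectic embeddings that starts at $\iota$. Up to isotopy, the final germ differs from $\iota_0$ by a change of framing of the symplectic normal bundle. The degree of this change is half the difference of the two Maslov indices, which is zero. Hence the path can be chosen to end at $\iota_0$. For small $\rho$ it gives an exact isotopy of tori.
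\end{proof}

\subsection{Labelled Chord Diagrams}\label{sec:diagrams}
A \emph{diagram} is a finite collection of disjoint two-point subsets of a circle, called chords, each of which has a label. Two endpoints are \emph{adjacent} if they are consecutive among all the endpoints. We consider two moves.
\begin{itemize}
\item[(I)] Delete a chord, provided that one of the two open arcs which it bounds contains only endpoints of chords with the same label.
\item[(II)] Delete two chords $\{x_1,y_1\}$ and $\{x_2,y_2\}$ with the same label, provided that $x_1$ is adjacent to $x_2$ and $y_1$ is adjacent to $y_2$.
\end{itemize}
A diagram is \emph{reduced} if neither move applies. Diagrams are \emph{equivalent} if they are related by these moves, their inverses, and homeomorphisms of the circle. The next lemma is the analogue of the uniqueness of minimal doodles \cite{Kho97}.

\begin{lemma}\label{lem:reduced}
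Each equivalence class contains exactly one reduced diagram, up to homeomorphism.
\end{lemma}

\begin{proof}
The moves decrease the number of chords. By the diamond lemma, it is enough to show that the results of any two moves on the same diagram have a common further reduction. Moves that involve disjoint sets of chords commute, because deleting chords preserves the hypotheses of (I) and (II).

Suppose that (I) deletes $c_1$ and (II) deletes $c_1,c_2$. Once $c_1$ is deleted, (I) applies to $c_2$, and we reach the result of (II).

Suppose that one move (II) deletes $c_1,c_2$ and another deletes $c_2,c_3$, with $c_1\neq c_3$. Each endpoint of $c_2$ then has an endpoint of $c_1$ on one side and an endpoint of $c_3$ on the other. The three labels agree, so the two results are homeomorphic.
\end{proof}

A closed immersed curve $\gamma:S^1\to\C$ is \emph{generic} if its only multiple points are transverse double points. Its \emph{Gauss diagram} has one chord $\gamma^{-1}(x)$ for each crossing $x$. We label this chord by the average of the winding numbers of $\gamma$ around the four quadrants at $x$. Let $\cD(\gamma)$ be the equivalent reduced diagram. From now on, reduced diagrams are considered up to homeomorphism and renaming of the labels. Removing a monogon from $\gamma$ is a move (I), and removing a bigon is a move (II). So $\cD(\gamma)$ depends only on the doodle of $\gamma$.

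\subsection{Punctured Pseudoholomorphic Curves}\label{sec:curves}
Let $L$ be a Lagrangian torus in a closed symplectic four-manifold $(X,\omega)$, and let $g$ be a flat metric on $L$. In a Weinstein neighborhood of $L$, use $g$-orthonormal coordinates $(\theta_1,\theta_2)$ and dual coordinates $p=(p_1,p_2)$, so that $\omega=\sum dp_i\wedge d\theta_i$. An $\omega$-tame almost complex structure $J$ on $X\sm L$ is \emph{adapted} if
\[
J\partial_{p_i}=|p|^{-1}\partial_{\theta_i}\qquad\text{near }L.
\]
Then $X\sm L$ has a negative cylindrical end, with coordinate $s=\log|p|$, over the unit cotangent bundle $T^3$. The simple Reeb orbits are the oriented simple closed geodesics. Those in a primitive class $e\in H_1(L)$ form a Morse--Bott circle $\Gamma_e$.

A \emph{curve} is a nonconstant finite-energy $J$-holomorphic punctured sphere in $X\sm L$, up to reparametrization. It defines a class in $H_2(X,L)$ of positive area. An end on an orbit of class $v$ contributes $-v$ to the boundary of this class. By Stokes' theorem, no curve is contained in the cylindrical end.

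When we consider ends on $\Gamma_e$, we rotate the coordinates so that $e$ points along the $\theta_1$-axis, and we put $\zeta=\arg p+i\theta_2$. Such an end is the graph of a function $\zeta(s,\theta_1)$, which is multivalued if the orbit is multiply covered. The Cauchy--Riemann equation for $u=(\theta,p)$, in holomorphic coordinates $x+iy$, reads $\partial_y\theta=|p|^{-1}\partial_xp$ and $\partial_yp=-|p|\,\partial_x\theta$. Its normal linearization along an orbit cylinder is
\begin{equation}\label{eq:lin}
\partial_s\zeta+i\,\partial_{\theta_1}\zeta+\operatorname{Re}\zeta=0 .
\end{equation}
Consider the nonzero periodic solutions of the form $e^{\kappa s}v(\theta_1)$ with $\kappa\geq0$. If $\kappa=0$, then $v$ is an imaginary constant. If $\kappa>0$, then
\[
v=c\big(\cos(m\theta_1+c')+i\tfrac m\kappa\sin(m\theta_1+c')\big),\qquad m=\sqrt{\kappa(\kappa+1)},
\]
and $v$ has \emph{positive} winding number.

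In addition to positivity of intersections and the adjunction formula \cite{McD91}, we use the following facts. This is the setting of \cite{CM18,DGI16}.

\begin{itemize}
\item[(F1)] \emph{Transversality} \cite[Section 3]{DGI16}, \cite{Wen10}. A curve with $k$ ends, each free to move in its circle of orbits, has index $k-2+\mu$. For $J$ generic away from $L$, the somewhere injective curves form a manifold of this dimension. For a generic path of such $J$ they form a manifold of dimension one higher. If $u$ is immersed, the kernel and cokernel of the linearized problem are those of a real linear Cauchy--Riemann operator $\mathbf D_u$ on the normal bundle. For ends on $\Gamma_e$, this operator acts on sections that converge exponentially at each end to a multiple of $\partial_{\theta_2}$, and this limit is the variation of the orbit.

\item[(F2)] \emph{Compactness} \cite{BEH03}. Let $J_n\to J$ be adapted structures that agree on a fixed neighborhood of $L$. A sequence of $J_n$-curves with bounded area and with ends in fixed homology classes has a subsequence converging to a stable connected building of arithmetic genus zero. The building has a top level in $X\sm L$ and possibly lower levels in $\R\times T^3$. Homology classes are preserved in the limit, and the orbits of the ends converge to the orbits at the bottom of the building.

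\item[(F3)] \emph{Asymptotics} \cite{HWZ96,Sie08}; see \cite[Section 4.1]{Wen10} for intersection theory in the Morse--Bott case. Consider two geometrically distinct ends on covers of the same orbit in $\Gamma_e$. On a common cover, their difference is $e^{\kappa s}(v(\theta_1)+o(1))$ as $s\to-\infty$, where $e^{\kappa s}v$ is a nonzero solution of \eqref{eq:lin} with $\kappa>0$. A nonzero element of $\ker\mathbf D_u$ has the same form at each end, with $\kappa\geq0$.
\end{itemize}

\section{The Chord Diagram of a Lagrangian Torus}\label{sec:invariant}

Throughout this section $L\subset X$ is \emph{integral}, meaning that $\omega(H_2(X,L))\subset\Z$. A class $\beta\in H_2(X,L)$ is \emph{annular} if
\[
\omega(\beta)=1,\qquad \mu(\beta)=0,\qquad \partial\beta=-2e\ \text{ with } e\in H_1(L)\text{ primitive}.
\]
We will show that the cylinders in the class $\beta$, regarded as chords on the circle $\Gamma_e$, form a diagram, and prove the following.

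\begin{thm}\label{thm:invariant}
For each flat metric $g$ on $L$ and each annular class $\beta$, this diagram determines a reduced diagram $\cD(L,g,\beta)$, independent of all other choices. It has the following properties.
\begin{itemize}
\item[(a)] $\cD(\phi(L),\phi_*g,\phi_*\beta)=\cD(L,g,\beta)$ for every symplectomorphism $\phi$ of $X$.
\item[(b)] For fixed $L$ and $g$, the number of chords of $\cD(L,g,\beta)$ is bounded independently of $\beta$.
\end{itemize}
\end{thm}

\subsection{Intersection Numbers}
Fix a small $\delta>0$. Let $W=X\sm\{|p|<\delta\}$, and let $T=\{p=(\delta,0)\}\subset\partial W$. A curve $u$ whose ends lie on covers of orbits in $\Gamma_e$ defines a class $[u]\in H_2(W,T)$ with boundary in $\Z e$.

Classes of this kind have an intersection pairing, defined by pushing one of them off $T$ in the direction of $\arg p$. Any two of them have representatives whose boundaries are disjoint circles in $T$, and the pairing is then the ordinary intersection number. In particular it is symmetric, and it can be computed by shifting the ends of one curve slightly in the $\theta_2$-direction.

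Suppose that two such classes $x,x'$ have the same image in $H_2(W,\partial W)=H_2(X,L)$. Then $x-x'$ comes from $H_2(\partial W,T)$. As $\partial W=T\times S^1$, it is represented by a closed surface in $\partial W$, so $(x-x')^2=0$. Therefore
\begin{equation}\label{eq:zero}
x\cdot x=x'\cdot x'=0\quad\Longrightarrow\quad x\cdot x'=0 .
\end{equation}

\begin{definition}
Let $\cM_\beta(J)$ be the set of cylinders $u$ in the class $\beta$ that have two simple ends on $\Gamma_e$ and satisfy $[u]\cdot[u]=0$. Let $\cP_\beta(J)$ be the set of planes $u$ in the class $\beta$ whose end doubly covers an orbit in $\Gamma_e$ and that satisfy $[u]\cdot[u]=0$. The \emph{label} of such a curve is $[u]$.
\end{definition}

These curves have area $1$ and $L$ is integral, so they are somewhere injective. The cylinders have index $0$ and the planes have index $-1$. We call $J$ \emph{regular} for $\beta$ if $\cP_\beta(J)$ is empty and $\cM_\beta(J)$ is transversely cut out. This holds for generic $J$.

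\begin{lemma}\label{lem:disjoint}
For every adapted $J$ the following hold.
\begin{itemize}
\item[(a)] Distinct elements of $\cM_\beta(J)\cup\cP_\beta(J)$ have no orbit of $\Gamma_e$ in common.
\item[(b)] Each $u\in\cM_\beta(J)$ is embedded, and its ends lie on distinct orbits.
\item[(c)] For $u\in\cM_\beta(J)$, each nonzero $\xi\in\ker\mathbf D_u$ has a nonzero limit at both ends.
\end{itemize}
\end{lemma}

\begin{proof}
Consider two distinct ends on the same orbit. By (F3), the difference of any two of their sheets winds positively along $\{s=s_0\}$ for $s_0\ll0$. Shift one end in the $\theta_2$-direction by a very small constant, cutting off the shift near $s=s_0$. The new difference has winding number zero as $s\to-\infty$. Hence the shift creates intersection points whose total algebraic count is strictly positive.

For (a), all intersections of two distinct curves $u,u'$ are positive. A common orbit would therefore give $[u]\cdot[u']>0$, contradicting \eqref{eq:zero}.

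For (b), the frame $(\partial_{\theta_1},\partial_{\theta_2})$ trivializes $TX$ along the ends. The relative Chern number of $u$ in this frame is $\mu(\beta)/2=0$, and $\chi(u)=0$. The adjunction formula thus reads $[u]\cdot[u]=2(d+d_\infty)$. Here $d\geq0$ counts the singularities of $u$, and $d_\infty$ counts the double points created by separating the two ends. The number $d_\infty$ is zero if the orbits are distinct and positive otherwise. Since $[u]\cdot[u]=0$, both numbers vanish.

For (c), the normal bundle of $u$ has relative Chern number $0$. Let $k_1,k_2$ be the winding numbers of $\xi$ at the ends. They are nonnegative by (F3). Both ends are negative, so the algebraic count of zeros of $\xi$ is $-k_1-k_2$. All zeros are positive by the similarity principle, so $k_1=k_2=0$. Hence $\kappa=0$ at both ends.
\end{proof}

\subsection{Compactness}

\begin{lemma}\label{lem:compact}
Let $J_n\to J$ be as in {\rm(F2)}. Let $u_n\in\cM_{\beta_n}(J_n)\cup\cP_{\beta_n}(J_n)$, where the $\beta_n$ are annular classes with the same boundary $-2e$. After passing to a subsequence, $\beta_n=\beta$ and $[u_n]$ are constant, and there is a curve $u$ with $[u]=[u_n]$ for which one of the following holds.
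\begin{itemize}
\item[(a)] The curves $u_n$ converge, without breaking, to $u\in\cM_\beta(J)\cup\cP_\beta(J)$.
\item[(b)] The curves $u_n$ are cylinders, $u\in\cP_\beta(J)$, and the orbits of both ends of $u_n$ converge to the orbit of $u$.
\end{itemize}
\end{lemma}

\begin{proof}
Take a limit building. Each nonconstant component of the top level has positive integer area, and the total area is $1$. So there is exactly one such component $u$.

Each nonconstant component of a lower level has a positive end, by Stokes' theorem, and so is joined to $u$ by a chain of components going upward. The building has genus zero. It follows that there are no nodes and that each lower component has exactly one positive end. No Reeb orbit is null-homologous in $T^3$, so each lower component also has a negative end. Therefore $u$ has at most as many ends as $u_n$.

If $u$ has as many ends as $u_n$, then each lower component is a cylinder with homologous ends. Homologous closed geodesics of a flat torus have equal length, so all these cylinders are trivial. By stability there are no lower levels, and (a) holds.

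Otherwise $u_n$ is a cylinder and $u$ is a plane whose end has class $2e$. The length of this end equals the total length of the two ends of $u_n$. So the lower levels have zero contact area, and they consist of branched covers of the cylinder over a single orbit. This is (b).
\end{proof}

If $J$ is regular for $\beta$, then $\cM_\beta(J)$ is compact and discrete, hence finite. By Lemma \ref{lem:disjoint}, the orbits of its elements form a diagram on $\Gamma_e$. We let $\cD(L,g,\beta)$ be the equivalent reduced diagram.

\subsection{Proof of Theorem \ref{thm:invariant}}
Two Weinstein charts agree near $L$ after a Hamiltonian isotopy that fixes $L$. So we may fix the chart. Let $J_0,J_1$ be regular for $\beta$, and join them by a generic path $J_t$ that is constant near $L$. Then $\cM=\bigsqcup_t\cM_\beta(J_t)$ is a one-manifold with boundary over $t=0,1$, on which the label is locally constant. The set $\cP=\bigsqcup_t\cP_\beta(J_t)$ is discrete and compact, hence finite, and it lies over $(0,1)$.

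Let $\widetilde\cM\to\cM$ be the double cover given by choosing an end, and let
\[
E:\widetilde\cM\longrightarrow[0,1]\times\Gamma_e
\]
record the time and the orbit of the chosen end. This map is injective by Lemma \ref{lem:disjoint}(a),(b). It is also an immersion. Indeed, at a critical point of $t$ the tangent line of $\cM$ is $\ker\mathbf D_u$, and Lemma \ref{lem:disjoint}(c) applies.

Each plane in $\cP$ determines a point $z\in(0,1)\times\Gamma_e$. Suppose that a sequence of points of $E(\widetilde\cM)$ converges to $z$. The limit curve $u$ of Lemma \ref{lem:compact} then shares an orbit with this plane, so it equals this plane. Consequently there are disjoint closed rectangles $R_z$, centered at the points $z$, such that every cylinder with an end in $R_z$ has the label of the plane at $z$. Choose smaller concentric open rectangles $R'_z$.

By Lemma \ref{lem:compact}, the cylinders that do not have both ends in one of the $R_z'$ form a compact subset of $\cM$. This subset contains $\partial\cM$. Let $\cM_0\subset\cM$ be a compact one-manifold with boundary that is a neighborhood of it. We now discard the cylinders outside $\cM_0$, which does not change the diagrams at $t=0$ and $t=1$.

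Perturb the function $t$ on $\cM_0$, relative to $\partial\cM$, to a Morse function that takes distinct values at its critical points and at the points of $\partial\cM_0\sm\partial\cM$. We ask that the latter are not critical. This is a purely topological modification, and $J_t$ plays no further role. If the perturbation is $C^1$-small, three things remain true:
\begin{itemize}
\item $E$ is an embedding over $\cM_0$;
\item each point of $\partial\cM_0\sm\partial\cM$ has both ends in some $R'_z$;
\item all the ends in $R'_z$ have the same label.
\end{itemize}

The level sets of $t$ now form a family of diagrams that changes at finitely many times. At a critical point, two chords with the same label appear or disappear. Because $E$ is an embedding, their endpoints are adjacent at both ends, so this is a move (II) or its inverse. At a point of $\partial\cM_0\sm\partial\cM$, one chord appears or disappears. The arc that it bounds inside $R'_z$ contains only endpoints with the same label, so this is a move (I) or its inverse. By Lemma \ref{lem:reduced}, $J_0$ and $J_1$ give the same reduced diagram. Property (a) follows by transporting $J$.

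For (b), choose $J$ regular for all the countably many annular classes, and cylindrical on $\{|p|\leq\delta\}$. By Stokes' theorem, a cylinder with two ends on $\Gamma_e$ has area at least $2\delta\operatorname{length}(e)$. So only finitely many classes $e$ occur. For each of them, Lemma \ref{lem:compact} and regularity show that the union of the sets $\cM_\beta(J)$ with $\partial\beta=-2e$ is finite. \qed

\section{Lagrangian Tori Fibered over a given Curve}\label{sec:fibered}

Fix $2<A\leq3$, and let $\sigma$ be the standard area form on $\C$. On $S^2(3)$ we use coordinates $h\in[0,3]$ and $\vartheta\in S^1$, where $h=\pi|z|^2$ on $D(3)$. The area form is $dh\wedge d\vartheta$. Let $\rho_t$ be the rotation $\vartheta\mapsto\vartheta+t$.

\subsection{The Construction}\label{sec:construction}
Let $\gamma$ be a generic closed curve in $D(B)$. A \emph{face} is a component $R$ of $D(B)\sm\gamma$. It has an area $\sigma(R)$, a winding number $w(R)$, and a number of corners $n(R)$.

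\begin{definition}
The curve $\gamma$ is \emph{admissible} if it has rotation number zero, if $\sum_Rw(R)\sigma(R)=0$, and if it is equipped with numbers $q(R)\in\frac12n(R)+\Z$ such that
\[
\sum_Rq(R)=0,\qquad\sum_Rw(R)q(R)=0,\qquad|q(R)|<\tfrac23\sigma(R).
\]
\end{definition}

The winding numbers of an admissible curve take both signs. Admissibility is preserved when $B$ increases.

Given such a curve, choose a compactly supported one-form $\alpha$ on $D(B)$ such that $d\alpha$ vanishes near $\gamma$, $\int_Rd\alpha=q(R)$ for each face, and $|d\alpha|<\frac23\sigma$. On $S^2(3)\times D(B)$ put
\[
\omega_\alpha=dh\wedge d\vartheta+\sigma+d\big((h-\tfrac32)\alpha\big)
=dh\wedge(d\vartheta+\alpha)+\sigma+(h-\tfrac32)\,d\alpha .
\]
The forms $\omega_{\tau\alpha}$, $\tau\in[0,1]$, are symplectic because $|h-\frac32|\leq\frac32$. The Moser vector field of the primitive $(h-\frac32)\alpha$ has compact support. It preserves $h$, because this primitive vanishes on $\partial_\vartheta$. Its flow therefore identifies $\omega_\alpha$ with the product form and preserves $P(A,B)$. We use this identification from now on. The projection $\pi$ to $D(B)$ has $\omega_\alpha$-symplectic fibers $F_x=\pi^{-1}(x)$.

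Extend $\gamma$ to an immersion $\nu(\theta_2,p_2)$ of a thin annulus with $\nu^*\sigma=dp_2\wedge d\theta_2$. Since $\int_\gamma\alpha=\sum wq=0$, we have $\nu^*\alpha=da$ for a function $a$ on the annulus. Since $A>2$, there is a symplectic embedding $j$ of a neighborhood of $\Delta=\overline{D(1)}$ into an open half of $D(A)$. Its image is disjoint from its rotation by $\rho_{1/2}$. Define
\[
\Phi(z,\theta_2,p_2)=\big(\rho_{-a(\theta_2,p_2)}\,j(z),\ \nu(\theta_2,p_2)\big),\qquad
L_\gamma=\Phi(\partial\Delta\times S^1\times\{0\}).
\]

\begin{lemma}\label{lem:torus}
For a sufficiently thin annulus, $\Phi$ is a balanced symplectic embedding into $P(A,B)$. Hence $L_\gamma$ is Hamiltonian isotopic in $\R^4$ to $\Theta(1)$.
\end{lemma}

\begin{proof}
The second formula for $\omega_\alpha$ shows that $\Phi$ is a symplectic immersion. To see that it is injective, it suffices to show that $a(s',0)-a(s,0)\in\frac12+\Z$ whenever $s<s'$ are the two parameters of a crossing. Let $w'$ be the winding number of the loop $\gamma|_{[s,s']}$. Then
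\[
a(s',0)-a(s,0)=\sum_Rw'(R)q(R)\equiv\tfrac12\sum_Rw'(R)n(R)\pmod 1 .
\]
The last sum is the sum, over all crossings, of the values of $w'$ on the four quadrants. A branch of the loop that passes straight through a crossing raises $w'$ by one on exactly two quadrants. So every crossing contributes an even number, except $\gamma(s)$. There the loop has a corner, one quadrant differs by one from the other three, and the contribution is odd. This proves injectivity.

Consider the loop $\Phi(\{z\}\times S^1\times\{0\})$. Its action is $\sum w\sigma-\frac32\int_\gamma\alpha=0$. Along it, $TL_\gamma$ is the sum of a line tangent to the fiber and a line in the symplectic complement of the fiber. The first line turns through a total angle $-2\pi\int_\gamma\alpha=0$. The second projects to the tangent line of $\gamma$, which has rotation number zero. The splitting deforms to the product splitting through the forms $\omega_{\tau\alpha}$, so the Maslov index is zero. The last assertion follows from Lemma \ref{lem:chekanov}.
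\end{proof}

The group $H_2(P(A,B),L_\gamma)\cong H_1(L_\gamma)$ has a basis $e,\lambda$. Here $e$ is the class of the disk $\Phi(\Delta\times\{\mathrm{pt}\})$, and $\lambda$ is the class bounded by the loop just considered. We have $(\omega,\mu)=(1,2)$ on $e$ and $(\omega,\mu)=(0,0)$ on $\lambda$.

\subsection{Computing the Diagram}
Let $X$ be a closed symplectic four-manifold with integral class which contains $S^2(3)\times D(B)$ as an open symplectic submanifold. Then $L_\gamma\subset X$ is integral. The fiber class $F$ has area $3$ and Maslov index $4$. So $\beta_k=F-2(e+k\lambda)$ is annular for every $k\in\Z$.

\begin{prop}\label{prop:compute}
For every flat metric $g$ on $L_\gamma$ we have $\cD(L_\gamma,g,\beta_0)=\cD(\gamma)$, and $\cD(L_\gamma,g,\beta_k)$ is empty for $k\neq0$.
\end{prop}

\begin{proof}
\emph{The almost complex structure.} Let $(\theta_1,p_1)$ be action-angle coordinates near $\partial\Delta$, with $p_1=0$ on $\partial\Delta$. Together with $(\theta_2,p_2)$ they give a Weinstein chart of $L_\gamma$. In this chart the fibers of $\pi$ are the cylinders on which $\theta_2$ and $p_2$ are constant.

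Diffeomorphisms of $L_\gamma$ that are isotopic to the identity extend to Hamiltonian diffeomorphisms of $X$. By Theorem \ref{thm:invariant}(a) we may thus assume that $g$ has constant coefficients in these coordinates, although they need not be orthonormal. For an adapted $J$, the cylinders on which $\theta_2$ and $p_2-bp_1$ are constant are holomorphic near $L_\gamma$, where $b=g_{12}/g_{11}$.

Choose a cutoff function $\chi$ with small support, equal to $1$ near $0$, and with $|b\,r\chi'(r)|<1$. Then
\[
(\theta,p_1,p_2)\longmapsto\big(\theta,\ p_1,\ p_2+bp_1\chi(|p|)\big)
\]
is a diffeomorphism that fixes $L_\gamma$. It carries the fibers to symplectic surfaces, since $\theta_2$ is still constant on them and they are still graphs over $(\theta_1,p_1)$. Replace $\pi$ by the transported fibration. We can now choose an adapted $J$ for which all the fibers over an open disk $D'\Subset D(B)$ containing $\gamma$ are $J$-holomorphic.

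\emph{The curves.} For $x\in D'\sm\gamma$ we have $\beta_k\cdot F_x=-2k\,w(x)$. If $k\neq0$ this is negative for some $x$, so there are no curves in the class $\beta_k$.

A curve $u$ in the class $\beta_0$ is disjoint from all these fibers $F_x$. It has an end on $L_\gamma$, so it meets some fiber over $\gamma$. An isolated intersection with that fiber would persist for nearby fibers. Hence $u$ is a component of $F_x\sm L_\gamma$ for some $x\in\gamma$.

If $x$ is not a crossing, the components are two planes with simple ends. If $x$ is a crossing, they are two planes with simple ends and one cylinder $u_x$. This cylinder has class $\beta_0$. It is embedded and its ends lie on distinct orbits, so $[u_x]\cdot[u_x]=0$ by adjunction. Thus $\cP_{\beta_0}(J)$ is empty and $\cM_{\beta_0}(J)=\{u_x\}$. The circle $\Gamma_e$ is the parameter circle of $\gamma$, and the chord of $u_x$ is $\gamma^{-1}(x)$.

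\emph{Regularity.} Let $u=u_x$ and $\gamma^{-1}(x)=\{s_1,s_2\}$. As the index is zero, we must show that every $\xi\in\ker\mathbf D_u$ vanishes. The map $d\pi$ identifies the normal bundle of $u$ with $T_xD'$. The fibers are holomorphic, so the constant section $\xi_v$ satisfies $\mathbf D_u\xi_v=0$ for every $v\in T_xD'$, although it need not be bounded in the cylindrical metric.

By the similarity principle, $\xi-\xi_v$ either vanishes identically or has only isolated zeros of positive index. Therefore the map $d\pi(\xi)$ from the cylinder to $T_xD'$ is constant or open. At the $i$th end it converges to a multiple of $\gamma'(s_i)$. If it were open, its image would be a nonempty bounded open subset of the plane with at most two boundary points, which is impossible. So it is a constant, and this constant is proportional to both $\gamma'(s_1)$ and $\gamma'(s_2)$. The crossing is transverse, so $\xi=0$.

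\emph{The labels.} Let $x_+$ be a point near the crossing $x$, in the quadrant with the largest winding number. The fiber $F_{x_+}$ is the union of a surface parallel to $u_x$ and two disks. Each of these is a copy of the disk $e$, extended by a collar that passes $L_\gamma$ over the left side of $\gamma$. The class $d\in H_2(W,T)$ of such a disk does not depend on its position along $\gamma$. Hence $[u_x]=[F_{x_+}]-2d$.

When $y$ crosses $\gamma$ from right to left, the class $[F_y]\in H_2(W)$ changes by a fixed class, that of the torus of normal circles over $\partial e$. So $[F_y]$ depends only on $w(y)$. It also determines $w(y)$, because $F_y\cdot\lambda=w(y)$. Finally, $T$ is isotopic in $X\sm L_\gamma$ to $\Phi(\partial D(r)\times S^1\times\{0\})$ with $r<1$, which bounds a solid torus there. So $H_2(W)\to H_2(W,T)$ is injective. It follows that $[u_x]=[u_{x'}]$ exactly when $x$ and $x'$ have the same label in the Gauss diagram.
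\end{proof}

\subsection{An Infinite Family of Bounded Area}
Let $N\geq4$ be even and prime to $3$. Consider the curve
\begin{equation}\label{eq:curve}
t\longmapsto(2+\cos3t)\,e^{iNt},\qquad t\in\R/2\pi\Z,
\end{equation}
shown in Figure \ref{fig:curve}. Its number of crossings grows with $N$, but only eight of its faces have an odd number of corners.

\begin{figure}[h]
\centering
\begin{tikzpicture}[scale=0.6]
\draw[thick,domain=0:360,samples=600,variable=\t] plot ({(2+cos(3*\t))*cos(4*\t)},{(2+cos(3*\t))*sin(4*\t)});
\end{tikzpicture}
\caption{The curve \eqref{eq:curve} for $N=4$. On the sphere it has eight triangular faces, and all its other faces are quadrilaterals.}
\label{fig:curve}
\end{figure}

\begin{lemma}\label{lem:family}
There is an admissible curve $\gamma_N\subset D(7)$ such that $\cD(\gamma_N)$ has $3(N-1)$ chords.
\end{lemma}

\begin{proof}
Distinct parameters $t,t'$ have the same image under \eqref{eq:curve} exactly when $N(t'-t)\equiv0$ and $3(t+t')\equiv0$ modulo $2\pi$. So the endpoints of the chords are $t=\pi m/3N$, where $m\in\Z/6N$ and $N\nmid m$. There are $3(N-1)$ chords. The partner $m'$ of $m$ is determined by
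\begin{equation}\label{eq:partner}
m'\equiv m\pmod 6,\qquad m'\equiv-m\pmod{2N}.
\end{equation}
Let $k\in\{1,\dots,N-1\}$ be the distance from $m$ to $2N\Z$. The crossing has radius $2+\cos(\pi k/N)$, and $k-1$ strands meet its ray from the origin at a larger radius. So its quadrants have winding numbers $k-1,k,k,k+1$, and its label is $k$.

\emph{The Gauss diagram is reduced.} The only adjacent endpoints with equal labels are the six pairs $\{iN-1,iN+1\}$, $i\in\Z/6$. A move (I) would require one of these pairs to be a chord, but their difference is not divisible by $6$. A move (II) would require the partners $y_1$ of $iN-1$ and $y_2$ of $iN+1$ to form such a pair. By the second congruence in \eqref{eq:partner}, $y_1\equiv1$ and $y_2\equiv-1$ modulo $N$, so we would have $y_1-y_2=2$. The first congruence gives $y_1-y_2\equiv-2\pmod6$, a contradiction.

\emph{Admissibility.} View the curve on the sphere $\C\cup\{\infty\}$. There is one face with winding number $0$ and one with winding number $N$, and both are triangles. For each $1\leq k\leq N-1$ there are three faces with winding number $k$. They are triangles if $k=1$ or $k=N-1$, and quadrilaterals otherwise.

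Move the point at infinity into a face with $k=N/2$. The winding numbers become $w=k-N/2$, and the rotation number changes from $N$ to $N-2(N/2)=0$. The Gauss diagram changes only by a shift of its labels.

By Moser's theorem, we can place the resulting curve in $D(7)$ with any positive face areas of sum $7$. Give each of the eight triangles area $4/5$. Give all the quadrilaterals the same small area, except for the outer face, which has $w=0$ and takes the remaining area. Put $q=0$ on the quadrilaterals and $q=\frac12$ on the faces with $k=0$ and $k=N$. On the three faces with $k=1$, and likewise on those with $k=N-1$, let $q$ take the values $\frac12,-\frac12,-\frac12$. Then $\sum q=0$. The symmetry $k\leftrightarrow N-k$ gives $\sum wq=\sum w\sigma=0$. Finally, $\frac12<\frac23\cdot\frac45$.
\end{proof}

\section{Hamiltonian Isotopies in Wider Cylinders}\label{sec:isotopies}

In a fiber of area larger than $3$ there is room for a triple point. In this section we show that the knotting then disappears.

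\begin{prop}\label{prop:unknot}
For $C>3$ and any two admissible curves $\gamma_0,\gamma_1$, the tori $L_{\gamma_0}$ and $L_{\gamma_1}$ are Hamiltonian isotopic in $Z(C)$.
\end{prop}

Let $\omega_0=d\lambda_0$ be the area form of the fiber $D(C)$, with $\lambda_0=h\,d\vartheta$. A \emph{rope} consists of
\begin{itemize}
\item a closed immersed plane curve $\gamma$ that encloses zero signed area, and
\item a smooth family of symplectic embeddings $j_s:\Delta\to D(C)$, $s\in S^1$, such that $j_s$ and $j_{s'}$ have disjoint images whenever $s\neq s'$ and $\gamma(s)=\gamma(s')$.
\end{itemize}
An admissible curve defines a rope with $j_s=\rho_{-a(s,0)}\circ j$. We first connect two such ropes, and then turn the path of ropes into a Hamiltonian isotopy.

\subsection{Connecting the Ropes}

\begin{lemma}\label{lem:ropes}
The ropes of $\gamma_0$ and $\gamma_1$ are joined by a smooth path of ropes.
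\end{lemma}

\begin{proof}
Both curves have zero signed area and rotation number zero. By the $h$-principle for Legendrian immersions in $\R^3$ \cite[Section 6.3]{Gei08}, they are joined by a regular homotopy $\gamma_t$ through curves of zero signed area. We take it generic, so that no point has more than three preimages under any $\gamma_t$.

We first choose smooth orientation-preserving embeddings $i_{t,s}:\Delta\to D(C)$ that satisfy the disjointness condition and agree with the given embeddings at $t=0,1$. To do so, shrink the given disks toward their centers. Join the two loops of centers by a generic homotopy $c_t$, so that each $(c_t,\gamma_t)$ is an embedded loop in four-space. At $t=0$ and $t=1$ the derivatives at the centers form contractible loops in $GL^+(2,\R)$, because $a$ is single-valued. So they extend over the homotopy, and we take very small disks centered on $c_t$. We may assume that everything is independent of $t$ near $t=0$ and $t=1$.

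Next we choose area forms $\tau_{t,x}$ on $D(C)$, depending smoothly on $(t,x)\in[0,1]\times\C$, such that $\tau_{t,x}-\omega_0$ has compact support and integral zero, and
\[
i_{t,s}^*\,\tau_{t,\gamma_t(s)}=\omega_0 .
\]
Near any given $(t,x)$ this prescribes the form on at most three disjoint disks. Their total prescribed area is at most $3<C$, so a local choice exists. The conditions are convex, so a partition of unity gives a global choice. We take $\tau_{t,x}=\omega_0$ for $t=0,1$.

Moser's theorem gives a smooth family of diffeomorphisms $\psi_{t,x}$ of $D(C)$ with $\psi_{t,x}^*\omega_0=\tau_{t,x}$, equal to the identity for $t=0,1$. The embeddings $j_{t,s}=\psi_{t,\gamma_t(s)}\circ i_{t,s}$ are symplectic and satisfy the disjointness condition.
\end{proof}

\subsection{Proof of Proposition \ref{prop:unknot}}
Let $\eta$ be a compactly supported one-form on $Z(C)$ that vanishes on vectors tangent to the fibers $D(C)\times\{x\}$. For $\Lambda\geq1$ put $\omega_{\Lambda,\eta}=\omega_0+\Lambda\sigma+d\eta$. Call the pair $(\Lambda,\eta)$ \emph{good} if $\omega_{\Lambda,\tau\eta}$ is symplectic for all $\tau\in[0,1]$.

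The form $\omega_{\Lambda,\tau\eta}^2-2\Lambda\,\omega_0\wedge\sigma$ does not depend on $\Lambda$. So if $\eta$ ranges over a compact family, all the pairs with $\Lambda$ large are good. For a good pair, the Moser flow and a dilation of the base identify $(Z(C),\omega_{\Lambda,\eta})$ with the standard cylinder. This identification depends smoothly on the pair.

Say that $\eta$ \emph{carries} a rope if the pullback of $\lambda_0+\eta$ under the embedding
\[
\Delta\times S^1\longrightarrow Z(C),\qquad(z,s)\longmapsto(j_s(z),\gamma(s)),
\]
has the form $\lambda_0+dG$. The image of $\partial\Delta\times S^1$ is then Lagrangian for every $\omega_{\Lambda,\eta}$. Its periods are $(1,0)$, because $\gamma$ encloses zero signed area. Hence a path of good pairs that carry a path of ropes gives an exact isotopy in the standard cylinder.

For $i=0,1$ let $\alpha_i$ be the form chosen for $\gamma_i$ in Section \ref{sec:construction}. Extend $h-\frac32$ from $[0,3]$ to a compactly supported function $f(h)$ on $[0,C)$ with $|f|\,|d\alpha_i|<\sigma$. Put $\eta_i=f(h)\alpha_i$. Then $(\Lambda,\eta_i)$ is good for all $\Lambda\geq1$. The form $\eta_i$ carries the rope of $\gamma_i$, since the pullback of $\lambda_0+\eta_i$ is $j^*\lambda_0-\frac32da$. The Moser flow preserves $h$, so for $\Lambda=1$ the resulting torus is $L_{\gamma_i}$.

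Now take the path of ropes from Lemma \ref{lem:ropes}. Each $j_{t,s}$ is symplectic, so the pullback of $\lambda_0$ to $\Delta\times S^1$ has the form $\lambda_0+dG_t+H_t\,ds$. The function $G_t$ is determined up to adding a function of $s$. We choose it smoothly in $t$, so that $G_0$ and $G_1$ are the functions that belong to $\eta_0$ and $\eta_1$. A form $\eta_t$ carries the rope at time $t$ provided that
\[
\eta_t\big(\gamma_t'(s)\big)=-H_t(z,s)\qquad\text{at the point }\big(j_{t,s}(z),\gamma_t(s)\big).
\]
This is a pointwise affine condition along a compact embedded submanifold of $[0,1]\times Z(C)$. A partition of unity gives a path $\eta_t$ from $\eta_0$ to $\eta_1$ that satisfies it. To obtain the isotopy, increase $\Lambda$ until all the pairs $(\Lambda,\eta_t)$ are good, let $t$ run from $0$ to $1$, and decrease $\Lambda$ to $1$. \qed

\subsection{Conclusion}
It remains to record what the diagram detects in $Z(3)$.

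\begin{lemma}\label{lem:cylinder}
Let $\gamma,\gamma'$ be admissible curves. If $L_\gamma$ and $L_{\gamma'}$ are Hamiltonian isotopic in $Z(3)$, then $\cD(\gamma)=\cD(\gamma')$.
\end{lemma}

\begin{proof}
By symmetry we may assume that $\cD(\gamma)$ is nonempty. Cut off the isotopy so that it is supported in $P(3,B)$ for a large integer $B$. Its time-one map $\phi$ extends to $X=S^2(3)\times S^2(B)$ and fixes the class $F$. The class $\phi_*e\in H_2(P(3,B),L_{\gamma'})$ has area $1$, so it equals $e+k\lambda$ for some $k$. Thus $\phi_*\beta_0=\beta_k$. For any flat metric $g$ on $L_\gamma$, Theorem \ref{thm:invariant}(a) and Proposition \ref{prop:compute} give
\[
\cD(\gamma)=\cD(L_\gamma,g,\beta_0)=\cD(L_{\gamma'},\phi_*g,\beta_k).
\]
This diagram is nonempty, so $k=0$, and the right-hand side is $\cD(\gamma')$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $L_N=L_{\gamma_N}\subset P(A,7)$, where $N\geq4$ is even and prime to $3$ and $\gamma_N$ is given by Lemma \ref{lem:family}. Part (a) is Lemma \ref{lem:torus}. The diagrams $\cD(\gamma_N)$ have different numbers of chords, so (b) follows from Lemma \ref{lem:cylinder} and Proposition \ref{prop:unknot}.

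For (c), suppose that $L_N=\phi_N(L)$ for infinitely many $N$, where $L$ is a fixed torus and the $\phi_N$ are symplectomorphisms of $X$. Fix a flat metric $g$ on $L$. Apply Proposition \ref{prop:compute} to the metric $(\phi_N)_*g$ on $L_N$. By Theorem \ref{thm:invariant}(a), the diagram $\cD(L,g,(\phi_N)_*^{-1}\beta_0)$ has $3(N-1)$ chords. This contradicts Theorem \ref{thm:invariant}(b). So each orbit contains only finitely many of the $L_N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:all}]
We modify $\gamma$ to an admissible curve without changing $\cD(\gamma)$. Add a small loop to an edge of the unbounded face, on the side of that face. The winding numbers now take both signs. Add further small loops to make the rotation number zero. These steps change the Gauss diagram only by inverses of move (I).

The sums $\sum n(R)$ and $\sum w(R)n(R)$ are divisible by $4$, as one sees by summing over the crossings. So we can choose $q(R)\in\frac12n(R)+\Z$ with $\sum q=0$, and then $\sum wq$ is an integer. Adding $1$ and $-1$ to the values of $q$ on two neighboring faces changes this integer by $\pm1$, so we can make it zero. Since $w$ takes both signs, we can apply a diffeomorphism of the plane so that all the faces are large and $\sum w\sigma=0$. The curve is now admissible in some $D(B)$, and we let $L(\gamma)$ be its torus. The theorem follows from Lemmas \ref{lem:torus} and \ref{lem:cylinder} and Proposition \ref{prop:unknot}.
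\end{proof}

\end{document}
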